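\documentclass[10pt]{article}
\usepackage{theorem,amsmath,amsfonts,latexsym}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{\large\textbf{Generating simple regular graphs edge by edge:\\
Wormald's conjecture holds for degrees 2 and 3\\ and fails for all degrees above 30}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A simple $d$-regular graph can be generated by repeatedly
joining a random pair of non-adjacent vertices that both have degree
less than $d$. Wormald conjectured in 1999 that the resulting graph is
contiguous to a uniformly chosen $d$-regular graph. We disprove the
conjecture for every $d\geq 31$. The second eigenvalue of the
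generated graph then stays above the value $2\sqrt{d-1}$ of the uniform
model, even after a small positive fraction of the edges has been
changed. We also prove the conjecture for $d=2$ and $d=3$. The degrees
$4\leq d\leq 30$ are left open.
\end{abstract}

\section{Introduction}

\noindent Britton, Deijfen and Martin-L\"of \cite{BDM} compared four
ways of generating a simple graph with a prescribed degree
distribution. They noted that it is an advantage if all graphs with the
same degrees are equally likely, and they asked for control of
properties other than the degrees. The two issues are connected. A graph
with prescribed degrees is typically used as a null model, so a generator
should not add any structure of its own. Exactly uniform generators
exist \cite{AGW,OAI}, but they are intricate, and it is natural to ask
what is lost by using a naive one; see \cite{G} for a survey.\medskip

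\noindent Loops and multiple edges can be erased afterwards, or the
construction can be restarted when they occur, and both options are treated in
\cite{BDM}. A third option is never to create them. Starting from the
empty graph, we add one edge at a time, chosen uniformly among those
that keep the graph simple and respect the prescribed degrees. This is
the \emph{degree-restricted process}, or the \emph{$d$-process} if all
prescribed degrees equal $d$. Answering a question of Erd\H{o}s,
Ruci\'nski and Wormald \cite{RW1} proved that, for fixed $d$, the
$d$-process on $n$ vertices ($dn$ even) ends in a $d$-regular graph with
probability tending to 1.\medskip

\noindent The output is not exactly uniform, but Wormald
\cite[Conjecture 6.1]{W} conjectured that it is \emph{contiguous} to the
uniform $d$-regular graph. This means that an event has probability
tending to 1 in one model if and only if it has in the other. Results on
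cycles for $d=2$ \cite{RW2,TWZ} and on connectivity for $d\geq3$
\cite{RW3} are consistent with the conjecture. Molloy, Surya and Warnke
\cite{MSW} showed that the degree-restricted process is far from uniform
for bounded degree sequences that are not nearly regular. Their argument
compares vertices of different degrees and does not apply to regular
graphs. As far as we know, the conjecture has not been decided for any
$d\geq2$.\medskip

\noindent We show that the answer depends on $d$. The conjecture is
false for all $d\geq31$, and true for $d=2$ and $d=3$. The reason for
the failure is that vertices that are completed late tend to be joined
to each other. This creates a hidden community structure, which for large $d$ is
strong enough to be visible in the spectrum.\medskip

\noindent Several of our tools are borrowed. Embedding a discrete
process in Poisson clocks is a standard device. Our criterion for a
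visible structure has the form of the Kesten--Stigum bound \cite{KS},
which plays the same role for planted partitions \cite{MNS}, and the
link between correlations along paths and the spectrum is in the spirit
of \cite{BSV}. For $d\leq3$ we use auxiliary variables as in \cite{ES},
and a swap of disagreement clusters as in \cite{vdB,S}. We deduce contiguity from
this swap directly, without the second moment computations that are
customary for such results.\medskip

\noindent In Section 2 we state the main theorem and describe a
construction of the process with random clocks. Section 3 treats large
degrees, and Section 4 the degrees 2 and 3. Section 5 contains some
comments. Four technical proofs are given in the Appendix.

\section{The degree-restricted process}

\noindent Throughout, $d\geq2$ is fixed, $m=dn/2$ is an integer and
$n\rightarrow\infty$. We write a.a.s.\ for ``with probability tending to
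1''. A vertex is \emph{unsaturated} if its degree is less than $d$. Let
$u_j$ be the number of unsaturated vertices before step $j$, and $A_j$ the
number of non-adjacent pairs of them. The $d$-process produces a given
admissible sequence of edges with probability $\prod_jA_j^{-1}$, and
\begin{equation}\label{eq:A}
{u_j\choose2}-\frac{du_j}{2}\leq A_j\leq{u_j\choose2},\qquad
u_j\geq\frac{2(m-j+1)}{d}.
\end{equation}
Write $P_n$ for the law of the process and of its final graph, $U_n$ for the uniform law
on simple $d$-regular graphs on the same vertices, and $\lambda_2$ for the second largest
adjacency eigenvalue. Friedman \cite{F} proved that, for $d\geq3$ and any
$\delta>0$, we have $\lambda_2\leq2\sqrt{d-1}+\delta$ a.a.s.\ under $U_n$.

\begin{theorem}\label{th:main}\mbox{}
\begin{itemize}
\item[\rm{(a)}] Let $d\geq31$. There is a $\delta>0$ such that, a.a.s.,
every $d$-regular graph on the same vertices that contains all but at
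most $\delta n$ of the edges generated by the $d$-process has
$\lambda_2>2\sqrt{d-1}+\delta$. In particular, the total variation
distance between $P_n$ and $U_n$ tends to 1.
\item[\rm{(b)}] Let $d\in\{2,3\}$. For any sequence $\mathcal{A}_n$ of
sets of graphs, $P_n(\mathcal{A}_n)\rightarrow0$ if and only if
$U_n(\mathcal{A}_n)\rightarrow0$.
\end{itemize}
\end{theorem}

\noindent By (b), the 3-process inherits every a.a.s.\ property of the
uniform cubic graph. For instance, its final graph is a.a.s.\
Hamiltonian \cite{RoW} and has $\lambda_2\leq2\sqrt2+o(1)$.

\subsection{A construction with random clocks}

\noindent Let $\gamma_k$ be a sum of $k$ independent standard
exponential variables, and put $Q_k(t)=P(\gamma_k>t)=P(\mathrm{Po}(t)<k)$
and $Q=Q_d$. The hazard rate $-Q'/Q$ increases strictly from 0 to 1.
Hence, given $\gamma_d>t$, the excess $\gamma_d-t$ is stochastically
smaller than $\gamma_d$. For $t\leq t'$ this gives
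\begin{equation}\label{eq:gamma}
\E\big[e^{\gamma_d/2}\,|\,\gamma_d>t\big]\leq2^de^{t/2},\qquad
\frac{Q(t')}{Q(t)}\leq2^de^{-(t'-t)/2}.
\end{equation}
Comparing the Poisson sums term by term, we also have
$Q_{d-1}(t)\leq(d-1)Q(t)/t$.\medskip

\noindent Fix a large number $\tau$ and let
$m_0=\lfloor\frac n2\int_0^\tau Q\rfloor$. Since $\int_0^\infty Q=d$,
the ratio $m_0/m$ is close to 1 but bounded away from it. Constants $c,C>0$ may
depend on $d$ and $\tau$, while $C_0,C_1,C_2$ depend only on $d$.\medskip

\noindent Give each vertex $d$ stubs. In the \emph{clock model}, the
stubs are placed in slots numbered $1,\ldots,2m$, and the stubs in the slots
$2j-1$ and $2j$ form the $j$th edge. There are two phases.

\begin{itemize}
\item[1.] Each vertex $v$ receives an independent copy $s_v$ of
$\gamma_{d+1}$, and each of its stubs receives an independent uniform time in
$[0,s_v]$. The stubs with the $2m_0$ smallest times
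$t_1<\cdots<t_{2m_0}$ fill the first $2m_0$ slots in this order. These
stubs, slots and edges are called \emph{early}, and the others \emph{late}.
\item[2.] As long as there are two unsaturated vertices, choose an
ordered pair of distinct unsaturated vertices uniformly, and a free stub
at each of them uniformly. Place these stubs in the next two slots.
\end{itemize}

\noindent The stub times of $v$ are distributed as the first $d$ points of a Poisson
process of rate 1. Hence each early slot is filled by a uniformly chosen
unsaturated vertex. In the first $m_0$ steps we have $u_j\geq cn$, so by
(\ref{eq:A}) any admissible edge has the same probability in the clock
model as in the $d$-process, up to a factor $1+O(1/n)$. It follows that
\begin{equation}\label{eq:compare}
c\leq\frac{P_n(e_1,\ldots,e_{m_0})}{P_{\rm clock}(e_1,\ldots,e_{m_0})}\leq C
\end{equation}
for every admissible sequence of $m_0$ edges. In particular, an a.a.s.\
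property of the early edges in the clock model also holds a.a.s.\ for
the first $m_0$ edges of the $d$-process.\medskip

\noindent Put $\tau_n=t_{2m_0}$, and call $\sigma_v=\min(s_v,\tau_n)$ the
\emph{level} of $v$ and of its stubs. Let $k_v$ be the number of early
stubs at $v$. A \emph{configuration} consists of the times $t_i$, the
levels and the placement of the stubs. It is \emph{valid} if the time of each early
stub is at most its level and all late stubs have level $\tau_n$.
Integrating out the late times, and $s_v$ when $s_v\geq\tau_n$, we find that the first phase
gives the weight $e^{-\sigma_v}(d-k_v)!/d!$ to the vertex $v$. The choice of
stubs in the second phase contributes $1/(d-k_v)!$. So a valid
configuration with all slots filled has density
\begin{equation}\label{eq:density}
(d!)^{-n}\prod_ve^{-\sigma_v}\prod_{j>m_0}\frac1{u_j(u_j-1)}.
\end{equation}
The \emph{environment} consists of the times, the levels and the
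placement of the late stubs. Given the environment, the placement of the
early stubs is uniform among the valid ones.\medskip

\noindent We call the environment \emph{regular} if the following holds,
uniformly in $0\leq x\leq\tau_n$, with fixed bounds for the error terms.
\begin{itemize}
\item[(E1)] $|\{i:t_i\leq x\}|=n\int_0^xQ+O(n^{0.55})$ and
$|\{v:\sigma_v<x\}|=n(1-Q_{d+1}(x))+O(n^{0.55})$.
\item[(E2)] $\min_v\sigma_v\geq2n^{-0.4}$, and
$$
\frac1n\sum_{v:\,\sigma_v\geq x}\frac{k_v}{\sigma_v}=Q(x)+o(1),\qquad
\frac1n\sum_{v:\,\sigma_v\geq x}\frac{k_v(k_v-1)}{\sigma_v^2}=Q_{d-1}(x)+o(1).
$$
\item[(E3)] For $0\leq k<d$, there are $(1+o(1))nP(\mathrm{Po}(\tau)=k)$
vertices with $k_v=k$.
\end{itemize}
The environment is a.a.s.\ regular. Indeed, (E1) follows from
Hoeffding's inequality and implies $\tau_n=\tau+O(n^{-0.45})$. The bound
on the minimum follows from $P(s_v<x)\leq x^3$ for $x\leq 1$. The rest is the law of
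large numbers, since $d\,\E[s_v^{-1};s_v\geq x]=Q(x)$ and
$d(d-1)\E[s_v^{-2};s_v\geq x]=Q_{d-1}(x)$. Note that (E2) gives
$\sum_v\sigma_v^{-2}\leq Cn$.

\subsection{The local structure}

\noindent The two lemmas below are proved in the Appendix.

\begin{lemma}\label{le:place} Condition on a regular environment and on
the slots of $O(n^{0.55})$ early stubs, possibly chosen adaptively. The
following holds uniformly for the remaining early stubs and slots.
\begin{itemize}
\item[\rm{(a)}] If $t_i\leq\sigma_h$, the stub $h$ is in slot $i$ with
probability $(1+o(1))/(nQ(t_i)\sigma_h)$.
\item[\rm{(b)}] Two stubs $g$ and $h$ are joined with probability at
most $C/(n\max(\sigma_g,\sigma_h))$.
\end{itemize}
\end{lemma}

\noindent Write $\langle\psi,\psi'\rangle=\int_0^\infty\psi\psi'Q\,dt$,
and define an operator on the corresponding $L^2$-space by
$$
(K\psi)(t)=\frac1{Q(t)}\int_0^\infty Q_{d-1}(\max(t,t'))\,\psi(t')\,dt'.
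$$
It is self-adjoint, has a positive kernel and satisfies $K1=d-1$, so its
norm is $d-1$. It is also positive semidefinite, because
\begin{equation}\label{eq:psd}
\langle\psi,K\psi\rangle=\E\Big[\Big(\int_0^{\gamma_{d-1}}\psi(t)\,dt\Big)^2\Big].
\end{equation}
Let $\Pi$ denote multiplication by the indicator of $[0,\tau]$. If the
edges of a graph carry weights $\psi(e)$, we write
$W_r=\sum\psi(e_0)\psi(e_r)$, where the sum is over all directed
non-backtracking walks $e_0,\ldots,e_r$ with $r+1$ edges.

\begin{lemma}\label{le:walks} In the clock model the following holds.
\begin{itemize}
\item[\rm{(a)}] Let $\psi$ be continuous with support in $[0,\tau)$, and
give the $j$th early edge the weight $\psi(t_{2j})$. In the graph of early
edges, $\sum_e\psi(e)/n\rightarrow\langle\psi,1\rangle/2$ and
$W_r/n\rightarrow\langle\psi,(\Pi K\Pi)^r\psi\rangle$ in probability, for each
$r\geq0$.
\item[\rm{(b)}] A.a.s., at most $C_0nQ(\tau)/\tau^2$ early edges have two
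endpoints that are unsaturated after the first phase.
\end{itemize}
\end{lemma}

\section{Large degrees}

\noindent The strength of the hidden structure is measured by
$$
\mu_d=\sup\big\{\langle\psi,K\psi\rangle:\ \langle\psi,1\rangle=0,\
\langle\psi,\psi\rangle=1\big\}.
$$

\begin{theorem}\label{th:outlier} Suppose that $\sqrt{d-1}<y<\mu_d$.
There is a $\delta>0$ such that, a.a.s., every $d$-regular graph on the
same vertices that contains all but at most $\delta n$ of the edges
generated by the $d$-process has $\lambda_2>y+(d-1)/y$.
\end{theorem}

\noindent\textbf{Proof:} Choose a continuous $\psi$ of compact support with
$\langle\psi,1\rangle=0$, $\langle\psi,\psi\rangle=1$ and
$\mu:=\langle\psi,K\psi\rangle>y$. Put $b=\max|\psi|$ and fix an odd
$r\geq3$ such that
\begin{equation}\label{eq:r}
\mu^{r-1}>2(r+1)y^rd^2b^2+2.
\end{equation}
By (\ref{eq:compare}) and Lemma \ref{le:walks}, the first $m_0$ edges of
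the $d$-process a.a.s.\ admit weights, bounded by $b$, for which $\sum_e\psi(e)/n$ and
$W_{r-1}/n,W_r/n,W_{r+1}/n$ are within $o(1)$ of the stated limits.\medskip

\noindent Let $G$ be a graph as in the theorem, and give weight 0 to its other
edges. Define $f(v)=\sum_{e\ni v}\psi(e)$ in $G$, and let $D_r$ be the matrix
that counts the non-backtracking walks of length $r$ between vertices of $G$. An
edge at an end of such a walk is either its terminal edge or extends
it. Hence, in $G$,
$$
f^{T}D_rf=W_{r+1}+2W_r+W_{r-1}.
$$
The graph $G$ and the graph of early edges differ in at most
$2\delta n+m-m_0$ edges, and each edge lies on a bounded number of the
walks concerned. As $\tau\rightarrow\infty$, we have
$\lim_n(m-m_0)/n\rightarrow0$ and $\Pi K\Pi\rightarrow K$ strongly. Since $K$ is
positive semidefinite, Jensen's inequality gives
$\langle\psi,K^{r-1}(1+K)^2\psi\rangle\geq\mu^{r-1}$. So, for $\tau$
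large and $\delta$ small, a.a.s.\ every such $G$ satisfies
\begin{equation}\label{eq:lower}
f^{T}D_rf\geq(\mu^{r-1}-1)n,\qquad
\frac{d^r}{n}\Big(\sum_vf(v)\Big)^2\leq n.
\end{equation}

\noindent Next, $D_r=p_r(D_1)$, where $p_1(x)=x$, $p_2(x)=x^2-d$ and
$p_{k+1}(x)=xp_k(x)-(d-1)p_{k-1}(x)$ for $k\geq 2$. If $x=z+z'$ with $zz'=d-1$, this recursion gives
$$
p_r(x)=\sum_{i=0}^rz^iz'^{\,r-i}-\sum_{i=0}^{r-2}z^iz'^{\,r-2-i}.
$$
Thus $|p_r(x)|\leq2(r+1)y^r$ for $|x|\leq y+(d-1)/y$. Also, $p_r$ is odd
and is non-negative for $x\geq2\sqrt{d-1}$, so $p_r(x)\leq0$ for
$x\leq-2\sqrt{d-1}$. If $\lambda_2(G)\leq y+(d-1)/y$, expanding $f$ in
eigenvectors therefore gives
$$
f^{T}D_rf\leq\frac{d^r}{n}\Big(\sum_vf(v)\Big)^2+2(r+1)y^rd^2b^2n.
$$
This contradicts (\ref{eq:r}) and (\ref{eq:lower}).\hfill$\Box$

\begin{prop}\label{prop:31} For all $d\geq31$ we have $\mu_d>\sqrt{d-1}$.
\end{prop}

\noindent\textbf{Proof:} Let $j>0$ be real. We have $\langle1,1\rangle=d$ and,
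using (\ref{eq:psd}) for the last identity,
$$
\langle t^j,1\rangle=\frac{\E[\gamma_d^{j+1}]}{j+1},\quad
\langle t^j,t^j\rangle=\frac{\E[\gamma_d^{2j+1}]}{2j+1},\quad
\langle t^j,Kt^j\rangle=\frac{(d-1)\E[\gamma_d^{2j+1}]}{(j+1)^2}.
$$
Subtracting from $t^j$ its projection on the constants, we obtain
\begin{equation}\label{eq:mu}
\mu_d\geq\frac{(d-1)(1-R)}{J+1-R},\qquad J=\frac{j^2}{2j+1},\quad
R=\frac{\Gamma(d+j+1)^2}{\Gamma(d+1)\Gamma(d+2j+1)}.
\end{equation}
It therefore suffices to find $j$ such that
\begin{equation}\label{eq:cond}
(1-R)(\sqrt{d-1}-1)>J.
\end{equation}
For $d=31,32,33$, take $j=6$. Then $J=36/13<2.7693$, and
$R=\prod_{i=1}^6(d+i)/(d+6+i)$ is less than $0.38134$, $0.39109$ and
$0.40057$ respectively. The left hand side of (\ref{eq:cond}) exceeds
$2.7698$, $2.78$ and $2.79$ respectively.\medskip

\noindent For $d\geq34$, take $j=\frac12+\sqrt{d+5/4}$, so that
$j^2=d+j+1$. Since $(\log\Gamma)''(x)>1/x$ and $1/x$ is convex,
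$$
-\log R\geq\int_0^j\!\!\int_0^j\frac{dx\,dx'}{d+1+x+x'}\geq\frac{j^2}{d+j+1}=1.
$$
So (\ref{eq:cond}) follows if
$$
(1-e^{-1})(\sqrt{d-1}-1)>\tfrac12\sqrt{d+5/4}+\frac1{8j+4},
$$
where the right hand side equals $J$. At $d=34$ the left hand side exceeds $2.999$ and the right hand side is below
$2.987$. The difference increases with $d$, since
$1-e^{-1}>1/2$.\hfill$\Box$\medskip

\noindent Theorem \ref{th:outlier}, Proposition \ref{prop:31} and
Friedman's theorem prove Theorem \ref{th:main} (a).\medskip

\noindent\textbf{Remark} The proof gives
$\mu_d\geq(2-2e^{-1}-o(1))\sqrt d$ as $d\to\infty$. Hence, for all large $d$, the
$d$-process a.a.s.\ ends in a graph with $\lambda_2>2.05\sqrt d$.

\section{Degrees two and three}

\noindent In this section $d\in\{2,3\}$. The idea is that a random switch
of two edges can nearly always be accompanied by a rearrangement of
slots and levels that preserves the density (\ref{eq:density}). This lets us
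couple the process with a uniform graph so that only a bounded
number of edges differ. We then show that changing these edges
cannot lower the probability of the graph by more than a bounded factor.

\subsection{The late edges}

\noindent A \emph{block} is a connected component of the graph formed by
all vertices and the late edges. It is \emph{trivial} if it consists of a single
vertex. The next result is proved in the Appendix.

\begin{prop}\label{prop:late} Let $\tau$ be large. Start the second
phase from any simple graph of early edges that satisfies (E3) and the
bound in Lemma \ref{le:walks} (b). With probability at least
$1-C_1\tau^{-1/3}-o(1)$, all slots are filled, the final graph is
simple, the blocks are trees, and
\begin{equation}\label{eq:blocks}
\sum_{B\textrm{ non-trivial}}|B|^5\leq C_1\tau nQ(\tau).
\end{equation}
\end{prop}

\noindent Call an environment \emph{good} if it is regular, all slots are filled, the blocks are
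trees and (\ref{eq:blocks}) holds. Let $\pi$ be the law of the clock
model conditioned on the environment being good and the graph being simple.\medskip

\noindent To compare $\pi$ with $P_n$, consider the hybrid that runs
the $d$-process for $m_0$ steps and then the second phase. Let
$\mathcal{S}$ be the set of edge sequences that satisfy the conclusions of
Proposition \ref{prop:late}. By (\ref{eq:A}), $P_{\rm hyb}\leq P_n$ on
$\mathcal{S}$, and hence
$P_n(\mathcal{A})\leq P_{\rm hyb}(\mathcal{A}\cap\mathcal{S})+1-P_{\rm hyb}(\mathcal{S})$
for any set $\mathcal{A}$ of graphs. Combining this with (\ref{eq:compare}) and
Proposition \ref{prop:late}, we see that the conditioning event for $\pi$
has probability at least $c$, and that
\begin{eqnarray}
P_n(\mathcal{A})&\leq&C\pi(\mathcal{A})+C_1\tau^{-1/3}+o(1),\label{eq:Ppi}\\
\pi(e_1,\ldots,e_m)&\leq&CP_n(e_1,\ldots,e_m).\label{eq:piP}
\end{eqnarray}

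\subsection{An exchange that preserves the measure}

\noindent Number the stubs at each vertex modulo $d$. Write $\bar h$ for
the stub joined to $h$, and $t_h$ for the time of $h$ if it is early. A
pair $(h,h')$ of stubs is \emph{closed} if both are early and
$$
\max(t_h,t_{h'})\leq\min(\sigma_h,\sigma_{h'}),
$$
and \emph{open} otherwise. Its \emph{children} are the pairs
$(h+i,h'+i)$, $1\leq i\leq d-1$.\medskip

\noindent Given stubs $a$ and $b$ at different vertices, we grow a list of
\emph{entry pairs}, starting with $(a,b)$. An open entry pair is called
\emph{active}. For each open child $(g,g')$ of an active pair, we add
$(\bar g,\bar g')$ to the list. The growth is \emph{clean} if all stubs
in the list, together with $\bar a$ and $\bar b$, belong to different
vertices. In that case we do the following.
\begin{itemize}
\item[1.] Swap the two slots in each entry pair and in each open child
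of an active pair.
\item[2.] Swap the levels of the two vertices of each active pair.
\end{itemize}

\noindent At the vertices of an active pair, the slots of the open pairs move together with
the levels. A closed pair remains valid if we swap its slots or its
levels. So the new configuration is valid. For each
open child $(g,g')$ of an active pair, the slots of $(g,g')$ and of $(\bar g,\bar g')$
are both swapped, so these two edges are kept. Hence the
matching of the stubs changes only in that $a$ is now joined to $\bar b$ and
$b$ to $\bar a$. In other words, $a$ and $b$ are transposed in the matching.\medskip

\noindent Each pair of stubs that was inspected is open afterwards if and only if it was open
before. So the growth from $(a,b)$ is the same in the new
configuration, and repeating the operation undoes it. Finally, a pair containing a late
stub is always open. Hence the new environment arises from the old one
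by relabelling vertices and stubs. It follows that goodness and the density
(\ref{eq:density}) are preserved.\medskip

\noindent Let $\iota_{ab}$ be this operation if the growth is clean and
the new graph is simple. Otherwise $\iota_{ab}$ does nothing, and we say
that it \emph{fails}. If $a$ and $b$ belong to the same vertex,
$\iota_{ab}$ just swaps their slots and never fails. We have shown that
each $\iota_{ab}$ is an involution that preserves $\pi$, and that it transposes
$a$ and $b$ in the matching unless it fails.\medskip

\noindent Call an edge, and its stubs, \emph{$\delta$-late} if its number
exceeds $(1-\delta)m$. The following estimate, proved in the Appendix, is
the step where $d\leq3$ is essential.

\begin{prop}\label{prop:fail} Let $\tau$ be large. For all small
$\delta>0$, all large $n$ and all stubs $a\neq b$,
\begin{itemize}
\item[\rm{(a)}] $\pi(\iota_{ab}\textrm{ fails})\leq C/n$;
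\item[\rm{(b)}] $\pi(\iota_{ab}\textrm{ fails},\ a\textrm{ is $\delta$-late})\leq C\sqrt\delta/n$.
\end{itemize}
\end{prop}

\subsection{Contiguity}

\begin{lemma}\label{le:couple} There is a coupling of graphs $G\sim\pi$
and $G'\sim U_n$ in which the expected number of edges of $G$ that are not
in $G'$ is at most $C$.
\end{lemma}

\noindent\textbf{Proof:} Number the stubs from 1 to $2m$, and let $j_k$ be
independent and uniform on $\{1,\ldots,k\}$. The product of the transpositions
$(k\ j_k)$ is a uniform permutation. Take an independent configuration with law $\pi$
and apply the maps $\iota_{kj_k}$ in turn, doing nothing if $j_k=k$.
The law remains $\pi$. To a copy of the initial matching, apply instead
the transpositions themselves. This copy becomes a uniform
matching. A step without failure does not change the number of edges in which the two
matchings differ, and a failure increases it by at most 2. By
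Proposition \ref{prop:fail} (a), the expected final difference is at most $C$.\medskip

\noindent The same argument applies to a uniform simple matching in place of
$\pi$, if we skip the transpositions that destroy simplicity. For given $a$,
only a bounded number of stubs $b$ have this effect. The graph of a uniform simple
matching has law $U_n$. Gluing the two couplings along the uniform
matching proves the lemma.\hfill$\Box$

\begin{lemma}\label{le:every} For small $\delta$ and large $n$, with
$\pi$-probability at least $1-C\delta^{1/4}$, every edge $e$ of the graph
$G$ satisfies $\pi(e\textrm{ is $\delta$-late}\,|\,G)\leq2\delta^{1/4}$.
\end{lemma}

\noindent\textbf{Proof:} Since $\pi$ is invariant under relabelling of the stubs at
a vertex, we may condition on the matching $M$ instead of $G$. Fix $M$ and stubs $a,b$ in
different edges, and apply first $\iota_{ab}$ and then $\iota_{\bar a\bar b}$, where bars refer to $M$.
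This map preserves $\pi$. If neither step fails, the matching is again
$M$, and $b$ holds the original slot of $a$. Hence
$$
\pi(M,\ a\textrm{ $\delta$-late})\leq\pi(M,\ b\textrm{ $\delta$-late})
+\pi(M,\ a\textrm{ $\delta$-late},\textrm{ a step fails}).
$$
If $a$ and $b$ are in the same edge, this holds without the last term.
Averaged over $b$, the first term on the right is at most $2\delta\pi(M)$.\medskip

\noindent Now sum the last term over $M$, $a$ and $b$. By Proposition \ref{prop:fail} (b), failures of the
first step contribute at most $Cn\sqrt\delta$. Suppose that only the second step fails. In the intermediate
configuration, which has law $\pi$, the partner of $b$ is then $\delta$-late, and the
exchange of the partners of $b$ and $a$ fails. As $(a,b)$ runs over all
pairs, so does this pair of partners, so the contribution is again at most
$Cn\sqrt\delta$. Therefore
$$
\E\sum_a\big(\pi(a\textrm{ $\delta$-late}\,|\,M)-2\delta\big)_+\leq C\sqrt\delta,
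$$
and Markov's inequality completes the proof.\hfill$\Box$\medskip

\noindent\textbf{Proof of Theorem \ref{th:main} (b):} Fix a large $\tau$ and a small
$\eta>0$, and couple $G$ and $G'$ as in Lemma \ref{le:couple}. Choose $k$ so
that at most $k$ edges of $G$ are missing from $G'$ with probability at least $1-\eta$.
Then choose $\delta$ so small that $2k\delta^{1/4}\leq1/2$ and
the property in Lemma \ref{le:every} has probability at least $1-\eta$. We
claim that, when both events occur,
\begin{equation}\label{eq:ratio}
P_n(G')\geq c'\pi(G),
\end{equation}
where $c'>0$ depends only on $d,\tau,k$ and $\delta$.\medskip

\noindent At least half of $\pi(G)$ comes from orderings of the edges in which
none of the missing edges is $\delta$-late. In these orderings, replace the missing edges by
the new ones, using a fixed bijection. This maps them injectively to
orderings of $G'$. Let $A_j'$ be the number of available pairs in the new ordering. For
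$j\leq(1-\delta)m+1$, the sets of unsaturated vertices differ in at most $4k$
elements, so (\ref{eq:A}) gives $A_j'/A_j\leq1+O(1/n)$. For larger $j$ these sets are
equal, so $A_j'\leq A_j+k$. Since $A_j\geq1$, (\ref{eq:A}) also shows that
$\sum_j1/A_j\leq C$. Hence $\prod_jA_j'/A_j$ is bounded, and
(\ref{eq:ratio}) follows from (\ref{eq:piP}).\medskip

\noindent Let $N$ be the number of simple $d$-regular graphs. Each of the events
$N\pi(G)<\eta$ and $NP_n(G')>1/\eta$ has probability at most $\eta$. So,
with probability at least $1-4\eta$,
$$
c'\eta\leq c'N\pi(G)\leq NP_n(G')\leq1/\eta.
$$
For any set $\mathcal{A}$ of graphs and all large $n$, this gives
$$
U_n(\mathcal{A})\leq4\eta+\frac{P_n(\mathcal{A})}{c'\eta},\qquad
\pi(\mathcal{A})\leq4\eta+\frac{U_n(\mathcal{A})}{c'\eta}.
$$
Since $\eta$ is arbitrary, $P_n(\mathcal{A}_n)\rightarrow0$ implies
$U_n(\mathcal{A}_n)\rightarrow0$. Conversely,
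$U_n(\mathcal{A}_n)\rightarrow0$ implies $\pi(\mathcal{A}_n)\rightarrow0$,
and then (\ref{eq:Ppi}) gives $\limsup P_n(\mathcal{A}_n)\leq C_1\tau^{-1/3}$.
Letting $\tau\rightarrow\infty$ completes the proof.\hfill$\Box$

\section{Concluding comments}

\noindent The $d$-process a.a.s.\ gives every vertex the prescribed degree, but
its value as a substitute for the uniform model depends on $d$. For
$d\leq3$, no test can tell the two models apart with error probabilities
tending to 0. For $d\geq31$, computing one eigenvalue is such a test,
and the bias cannot be removed by changing $o(n)$ edges. For large degrees one
should thus prefer a method such as that of Steger and Wormald \cite{SW}, which
chooses free stubs rather than vertices and is asymptotically uniform.\medskip

\noindent We have not settled the degrees $4\leq d\leq30$, and we have not
shown that there is a single threshold in $d$. Heuristically, the $r$th generation of the
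growth in Section 4.2 has expected size of order $\mu_d^r$. Taking $j=2$ in
(\ref{eq:mu}) gives $\mu_4>1$, so we expect that a new idea is needed already for
$d=4$. It is also open whether contiguity can fail when
$\mu_d<\sqrt{d-1}$. In that case there might be a range of degrees where the output is
far from uniform although this is hard to detect.

\section*{Appendix}

\noindent\textbf{Proof of Lemma \ref{le:place}:} Call the remaining early
stubs and slots free, and fill the free slots in decreasing order. A
stub that is allowed in one slot is allowed in all earlier slots. Hence the
number $N_i$ of stubs available for slot $i$ does not depend on the
previous choices, and uniform choices produce a uniform valid placement.
Here $N_i$ is the number of free slots up to $i$, minus the number of free stubs with
level below $t_i$. Since $\int_0^xQ-d(1-Q_{d+1}(x))=xQ(x)$, (E1) gives
$$
N_i=nt_iQ(t_i)+O(n^{0.55}).
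$$
The probability in (a) equals $N_i^{-1}\prod(1-1/N_{i'})$, where the product is over the
free slots $i'$ with $t_i<t_{i'}\leq\sigma_h$. If $t_i\geq n^{-0.4}$, the
relative errors in $N_i$ and $N_{i'}$ are $O(n^{-0.05})$. Partial summation with (E1) then gives
$\sum1/N_{i'}=\log(\sigma_h/t_i)+o(1)$, and (a) follows. All free slots with
times below $2n^{-0.4}$ are exchangeable by (E2), and some of them have times
above $n^{-0.4}$. So (a) also holds for $t_i<n^{-0.4}$.\medskip

\noindent For (b), apply (a) twice, and note that at most
$Cn\min(\sigma_g,\sigma_h)$ pairs of slots are possible for the edge.\hfill$\Box$\medskip

\noindent\textbf{Proof of Lemma \ref{le:walks}:} Condition on a regular
environment. The limit of $\sum_e\psi(e)/n$ follows from (E1). By Lemma
\ref{le:place} (b), two given stubs are joined with conditional
probability $O(n^{-0.6})$. So the expected number of walks of a given length that repeat a
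vertex is $o(n)$.\medskip

\noindent Any other walk with $r+1$ edges is specified by its vertices, an early
stub at each end vertex, an ordered pair of early stubs at each inner vertex, and
a slot for the first stub of each edge. By Lemma \ref{le:place} (a), an edge with
time $x$ between vertices of levels $\sigma,\sigma'\geq x$ contributes the factor
$(1+o(1))/(n^2Q(x)^2\sigma\sigma')$ to its probability. By (E1), the slots
have density $nQ(x)$. By (E2), summing over an end vertex gives
$nQ(x)+o(n)$, and summing over an inner vertex between edges with times $x,x'$ gives
$nQ_{d-1}(\max(x,x'))+o(n)$. Each single vertex contributes $O(n^{0.8})$ to these
sums, so the requirement that vertices and slots are distinct is negligible. Hence
$\E[W_r]/n$ tends to
$$
\int_{[0,\tau]^{r+1}}\psi(x_0)Q(x_0)\psi(x_r)Q(x_r)
\frac{\prod_{i=1}^rQ_{d-1}(\max(x_{i-1},x_i))}{\prod_{i=0}^rQ(x_i)}\,dx,
$$
which equals $\langle\psi,(\Pi K\Pi)^r\psi\rangle$. For two disjoint walks the same
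computation factorizes, and only $O(n)$ pairs of walks intersect. So the
variance is $o(n^2)$, which proves (a).\medskip

\noindent For (b), use the same argument for single edges with unsaturated endpoints.
By (E3), the sum of $k_v/\sigma_v$ over these vertices is
$nQ_{d-1}(\tau)+o(n)$. So the number of such edges, divided by $n$, tends in
probability to $\frac12Q_{d-1}(\tau)^2\int_0^\tau dx/Q(x)$. By (\ref{eq:gamma}), the integral is at most
$2^{d+1}/Q(\tau)$, and we have
$Q_{d-1}(\tau)\leq(d-1)Q(\tau)/\tau$.\hfill$\Box$\medskip

\noindent\textbf{Proof of Proposition \ref{prop:late}:} In this proof, $C$
does not depend on $\tau$. Run the second phase in continuous time
$t\geq\tau$. When there are $u=u(t)$ unsaturated vertices, each pair of them is joined at rate
$1/(u-1)$. Each unsaturated vertex then loses a free stub at rate
1, and for the moment computations we let this continue if $u=1$. Let $H(t)$ be the
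number of vertices with at least two free stubs. Put $\bar u(t)=nQ(t)$,
and define $t^*$ by $\bar u(t^*)=\sqrt{\log n}$, so that $t^*\sim\log n$.\medskip

\noindent By (E3), we have $\E[u(t)]=(1+o(1))\bar u(t)$ and
$\E[H(t)]=(1+o(1))nQ_{d-1}(t)\leq C\bar u(t)/t$. Each of $u(t)$ and $H(t)$ is the
final value of a sum of martingales, one for each vertex, of which at most two jump at
a time. Its variance is therefore at most twice its mean. Apply Chebyshev's inequality
at the times $\tau,\tau+1,\ldots$ up to $t^*+1$. The probability that
$u<\bar u/2$ or $H>\bar ut^{-2/3}$ at one of these times is at most
$C\sum t^{1/3}/\bar u(t)=o(1)$. By monotonicity, a.a.s.
\begin{equation}\label{eq:uH}
u(t)\geq\bar u(t)/6,\qquad H(t)\leq3\bar u(t)t^{-2/3}\qquad(\tau\leq t\leq t^*).
\end{equation}
Also, $H(t^*)=0$ a.a.s., since $\E[H(t^*)]\rightarrow0$.\medskip

\noindent Consider only the vertices that are unsaturated at time $\tau$, and let blocks and distances
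refer to the late edges created so far. Put $\phi_x=4^{r-1}$ if $x$ has
$r\geq1$ free stubs, and $\phi_x=0$ otherwise. With sums over ordered pairs $(x,y)$ in
the same block, define
$$
X=\sum32^{\dist(x,y)},\qquad Y=\sum32^{\dist(x,y)}\phi_y,
$$
$$
Z=\sum_{x\neq y}32^{\dist(x,y)}\phi_x\phi_y+\sum_{\textrm{early edges }xy}\phi_x\phi_y.
$$
Initially $X,Y\leq C\bar u(\tau)$ and $Z\leq C\bar u(\tau)/\tau^2$. Call a new
edge \emph{bad} if it lies within a block or repeats an early edge. Bad
edges occur at rate at most $Z/(u-1)$. At the first bad edge we
stop and set $X=Y=Z=0$. We also stop at $t^*$, or when (\ref{eq:uH}) is violated,
or when $\widetilde Z:=Z/\bar u$ exceeds a small constant $z_0$ depending only on $d$.\medskip

\noindent Suppose that vertices $a,b$ in different blocks are joined. The new terms in $X$, $Y$ and $Z$
add up to $64\beta_a\beta_b$, $32(\beta_a\alpha_b+\beta_b\alpha_a)$ and
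$64\alpha_a\alpha_b$ respectively. Here $\beta_a=\sum_x32^{\dist(x,a)}$ and
$\alpha_a=\sum_x32^{\dist(x,a)}\phi_x$, with sums over the old block of $a$ and with $\phi_a$ taken after the jump.
Summing over the unsaturated vertices $a$, we have $\sum\beta_a\leq Y$ and
$\sum\alpha_a\leq4H+Z$. Moreover, $\phi_x$ drops by at least three quarters
when $x$ loses a stub. So, before stopping, the drifts of $X$, $Y$ and $Z$ are at
most
$$
\frac{CY^2}{\bar u},\qquad-\frac34Y+\frac{CY(H+Z)}{\bar u},\qquad
-1.4Z+\frac{C(H+Z)^2}{\bar u}
$$
respectively. Recall that $-\bar u'/\bar u\leq1$. For $z_0$ small and $\tau$ large, it follows that the drift of
$\widetilde Z$ is at most $-0.2\widetilde Z+Ct^{-4/3}$, and that the drift of $Y$ is at
most $-0.7Y$.\medskip

\noindent By the first of these bounds, both $\widetilde Z$ at the stopping time and
$\int\widetilde Z\,dt$ up to that time have expectation at most $C\tau^{-1/3}$. So we
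reach $t^*$ with probability at least $1-C\tau^{-1/3}-o(1)$. The same bound gives
$$
\E[Z(t^*);\ t^*\textrm{ is reached}]\leq
C\bar u(t^*)\big(e^{-0.2(t^*-\tau)}+(t^*)^{-4/3}\big)\rightarrow0.
$$
By the second bound and the maximal inequality for supermartingales,
$Y(t)\leq\tau^{1/3}Y(\tau)e^{-0.7(t-\tau)}$ up to the stopping time, except with
probability $\tau^{-1/3}$. Stop also if this fails. Since
$\bar u(t)\geq\bar u(\tau)e^{-(t-\tau)}$, the stopped value of $X$ then has expectation at most
$C\tau^{2/3}\bar u(\tau)$.\medskip

\noindent Thus, with probability at least $1-C\tau^{-1/3}-o(1)$, we reach $t^*$
without bad edges, with $H=Z=0$ and with $X\leq C\tau\bar u(\tau)$. A block of
diameter $\ell$ has at most $3\cdot2^\ell$ vertices, so $\sum|B|^5\leq3^5X$. The
unsaturated vertices now have one free stub each. They are even in number, pairwise
non-adjacent and in different blocks. So the remaining slots are all
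filled without bad edges, and each block merges at most once more. This multiplies
$\sum|B|^5$ by at most 16.\hfill$\Box$\medskip

\noindent\textbf{Proof of Proposition \ref{prop:fail}:} By symmetry, we may
take $a$ and $b$ to be uniformly random stubs at different vertices. Given the
configuration and $a$, only a bounded number of choices of $b$ make the new graph
non-simple. It therefore suffices to bound the probability that the growth is not
clean. Since the conditioning event for $\pi$ has probability at least $c$, we may do this in the clock model,
conditionally on a good environment.\medskip

\noindent Give each vertex the weight $w_v=1+\sigma_v^{-1/2}$, and let $w(B)$ be the
total weight of a block $B$. Write $B_h$ for the block of the stub $h$. We will show that, if
$B_a\neq B_b$, then
\begin{equation}\label{eq:goal}
P(\textrm{not clean}\,|\,a,b)\leq C\big(w(B_a)^2+w(B_b)^2\big)/n.
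\end{equation}
By (E2) and (\ref{eq:blocks}), $\E[w(B_b)^2]\leq C$. Also
$P(B_b=B_a\,|\,a)\leq C|B_a|/n$. So (\ref{eq:goal}) bounds the probability given $a$ by
$Cw(B_a)^2/n$, which proves (a). For small $\delta$, a $\delta$-late stub is late, and then
$w(B_a)\leq2|B_a|$. By (\ref{eq:blocks}) and the Cauchy--Schwarz inequality,
$\E[w(B_a)^2;\ a\textrm{ $\delta$-late}]\leq C\sqrt\delta$, which proves (b).\medskip

\noindent\emph{The exploration.} To \emph{examine} an early stub means to reveal its slot and
its partner, and then to \emph{reserve} the block of the partner. If this block is already reserved, we have a
\emph{collision}. Begin by reserving $B_a$ and $B_b$ and examining those of $a,b$ that are early.
In each subsequent step, take an unprocessed active pair and examine the early stubs in its
children. This determines the new active pairs. Stop at the first collision, or when
all active pairs have been processed, or after $\lceil n^{0.55}\rceil$ steps. Let $S$ be the
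number of steps and $L$ the total weight of the reserved vertices.\medskip

\noindent The blocks are trees, and within a block the growth moves away from the point of
entry. So the growth is clean unless there is a collision or $S\geq n^{0.55}$. By
Lemma \ref{le:place} (b), a stub at $v$ is joined to a given stub at $v'$ with conditional
probability at most $Cw_vw_{v'}/n$. Each stub is examined at most once, so a
collision has probability at most $C\E[L^2]/n$. By Lemma \ref{le:place} (b), (E2) and
(\ref{eq:blocks}), the weight of a newly reserved block has a bounded
conditional second moment. Hence
$\E[L^2]\leq C(w(B_a)^2+w(B_b)^2+\E[S^2])$. To prove (\ref{eq:goal}), it now suffices to show that
\begin{equation}\label{eq:S}
\E[S^2]\leq C\big(|B_a|^2+|B_b|^2\big).
\end{equation}

\noindent\emph{Costs and credits.} Let $\eps>0$ be a constant to be chosen. If step $k$ processes a pair with
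levels $\sigma\geq\sigma'$, define its cost as
$$
c_k=\sigma-\sigma'+\eps\big(e^{\sigma/2}+e^{\sigma'/2}\big).
$$
Each new active pair $(h,h')$ earns the credit $|\sigma_h-\sigma_{h'}|$. In addition, each early
stub $h$ in such a pair earns $\eps V_h$, where $V_h=e^{\sigma_h/2}|B_h|$. Let $\xi_k$ be
the total credit earned in step $k$, with $\xi_k=0$ after a collision. All vertices in
a block have the same level, and each vertex is in at most one processed pair.
Hence
$$
\sum_{k\leq S}c_k\leq C(|B_a|+|B_b|)+\sum_{k\leq S}\xi_k.
$$
As above, $\E[\xi_k^2\,|\,\textrm{past}]\leq C$. We show below that
\begin{equation}\label{eq:drift}
\E[\xi_k\,|\,\textrm{past}]\leq c_k-\eps.
\end{equation}
Then $\eps S\leq C(|B_a|+|B_b|)+\Xi_S$, where $\Xi$ is a martingale with $\Xi_0=0$ and
$\E[\Xi_S^2]\leq C\E[S]$. Taking first the mean and then the second moment gives
(\ref{eq:S}).\medskip

\noindent\emph{The law of one examination.} Let $g$ be an early stub of level $\sigma$. By Lemma
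\ref{le:place} (a), (E1) and (E2), the time $t=t_g$ is asymptotically uniform on
$[0,\sigma]$. Given $t$, the level $\rho$ of $\bar g$ is asymptotically distributed as
$\min(\gamma_d,\tau)$ conditioned on $\gamma_d>t$. This holds uniformly in the past. Treating trivial and non-trivial blocks
separately, we get from (\ref{eq:gamma}) and (\ref{eq:blocks}) that, for large $n$,
\begin{equation}\label{eq:V}
\E[V_{\bar g}\,|\,t]\leq2^de^{t/2}+
\frac{de^{\tau/2}\cdot C_1\tau nQ(\tau)}{nQ(t)\tau}+o(1)\leq C_2e^{t/2},
\end{equation}
where we may take $C_2\geq1$. Averaging over $t$ gives
$\E[V_{\bar g}]\leq2C_2(e^{\sigma/2}-1)/\sigma+o(1)$, and this bound increases with $\sigma$. At most four stubs
are examined in a step. Put $s_1=16C_2$. If the larger level $\sigma$ of the
processed pair is at least $s_1$, the terms $\eps V_h$ therefore contribute at most
\begin{equation}\label{eq:half}
\tfrac12\eps e^{\sigma/2}+o(1)
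\end{equation}
to the expected credit.\medskip

\noindent Next, suppose that $\sigma'\leq\sigma<\tau_n$, so that all stubs at the two vertices are early.
Consider a child $(g,g')$, with times $t,t'$ and with partners of levels $\rho,\rho'$. It gives
a new active pair exactly when $t>\sigma'$ and $\rho'<t_{\bar g}$, where
$t_{\bar g}=t+o(1)$. We compute in the limiting law, in which $(t,\rho)$ and $(t',\rho')$ are
independent. Let $\mathcal{O}$ be the event that $t>\sigma'$ and $\rho'<t$.\medskip

\noindent Given $t\leq\sigma'$, the levels $\rho$ and $\rho'$ have the same law. The same is true given
$t>\sigma'$ and $\rho'\geq t$. On $\mathcal{O}$ we have $\rho>\rho'$. Hence, with
$\nu(t)=\E[\min(\gamma_d,\tau)\,|\,\gamma_d>t]$,
$$
\E[|\rho-\rho'|;\mathcal{O}]=\E[\rho]-\E[\rho']=\int_0^1\big(\nu(x\sigma)-\nu(x\sigma')\big)\,dx.
$$
With $\chi=-Q'/Q$, we have
$\nu'(t)=\chi(t)(\nu(t)-t)\leq\chi(t)\E[\gamma_d-t\,|\,\gamma_d>t]$. The last expression is continuous and does not depend on
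$\tau$. It is less than 1 because $\chi$ is strictly increasing. Let $\kappa<1$ be its
maximum on $[0,s_1]$. Since $(d-1)\int_0^1x\,dx\leq1$, we obtain
\begin{equation}\label{eq:contract}
(d-1)\E[|\rho-\rho'|;\mathcal{O}]\leq
\left\{\begin{array}{ll}\kappa(\sigma-\sigma')&\textrm{if }\sigma\leq s_1;\\
\sigma-\sigma'&\textrm{otherwise.}\end{array}\right.
\end{equation}
The density of $\gamma_d$ is at most 1, so for $\sigma\leq s_1$ we also have
\begin{equation}\label{eq:PO}
P(\mathcal{O})\leq P(t>\sigma')P(\rho'<\sigma)\leq\sigma-\sigma'.
\end{equation}
For finite $n$, these bounds hold with an additional error $o(1)$, uniformly. To see this, pass to a
subsequence along which $\sigma$ and $\sigma'$ converge. The boundary of $\mathcal{O}$ is a null set for the limiting law if $\sigma$ has a positive limit, and
$P(\mathcal{O})\rightarrow0$ if $\sigma\rightarrow0$.\medskip

\noindent\emph{Proof of (\ref{eq:drift}).} Choose
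$\eps=(1-\kappa)e^{-s_1/2}/(4C_2)$, which does not depend on $\tau$. Then choose $\tau>s_1$ so large that
$\eps e^{\tau/2}>5\tau$. There are three cases.

\begin{itemize}
\item[(i)] Suppose that $\sigma<s_1$. On $\mathcal{O}$ we have $\rho'<s_1$, so the block of $\bar g'$ is trivial
and $V_{\bar g'}\leq e^{s_1/2}$. The event $\mathcal{O}$ does not involve the choice of $\bar g$, so
(\ref{eq:V}) bounds the conditional mean of $V_{\bar g}$ by $C_2e^{s_1/2}$. By
(\ref{eq:contract}) and (\ref{eq:PO}), the expected credit is at most
$$
\big(\kappa+4C_2\eps e^{s_1/2}\big)(\sigma-\sigma')+o(1)\leq c_k-2\eps+o(1).
$$
\item[(ii)] Suppose that $s_1\leq\sigma<\tau_n$. By (\ref{eq:half}) and (\ref{eq:contract}), the expected
credit is at most $\sigma-\sigma'+\frac12\eps e^{\sigma/2}+o(1)\leq c_k-2\eps+o(1)$.
\item[(iii)] Suppose that $\sigma=\tau_n$. By (\ref{eq:half}), the expected credit is at most
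$2\tau_n+\frac12\eps e^{\sigma/2}+o(1)\leq\eps e^{\sigma/2}\leq c_k-\eps$.
\end{itemize}

\noindent This proves (\ref{eq:drift}) for large $n$, and with it the proposition.\hfill$\Box$

\end{document}
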